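\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathsf B}
\newcommand{\tate}{\mathsf t}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cone}{cone}

\title{Gapped Phases of Pauli Stabilizer Codes in Three Dimensions}
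\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify periodic Pauli stabilizer states in three dimensions. The qudits may have arbitrary dimensions, and the excitations may be mobile, fractonic, or both. Two states are related by a quantum cellular automaton, after adding ancillas, if and only if their modules of point charges, equipped with the topological spin, become isomorphic after coarse-graining. This condition is necessary even for equivalence under almost local automorphisms, which need be neither Clifford nor periodic. Point charges and their spins are therefore invariants of the gapped phase, and they determine it up to an invertible state. The proof implements algebraic surgery by non-Clifford automata and eliminates the statistics of flux loops by means of an Arf invariant. We also show that in every dimension a stabilizer state without charges is disentangled by an automaton, and that there is a perfect theory of planons which no Pauli code realizes.
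\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In this paper we determine when two periodic Pauli stabilizer states in three dimensions belong to the same phase of matter, up to invertible states. Ruba and Yang \cite{RY24,RY26} attach to a stabilizer code a sequence of modules over a Laurent polynomial ring, called charge modules or duality defects, and equip them with braiding pairings and quadratic refinements. These data are preserved by periodic Clifford transformations. Their value as a description of phases rests on two further questions: do they survive an arbitrary deformation of a gapped Hamiltonian, and do they identify the phase? We show that in three dimensions the module of point charges, with its quadratic form, does both.

The theorems are stated in Section~\ref{sec:results}. Their physical content and their relation to earlier work are discussed in Section~\ref{sec:physics}.

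\subsection{Main results}\label{sec:results}

Let $\Lambda=\Z^d$, $R=\Z[\Lambda]$ and $\T=\mathbb Q/\Z$. The qudits in a unit cell are described by a finite abelian group $G$. Modulo phases, the Pauli operators of finite support form the $R$-module
\begin{equation}
P=\bigl(G\oplus\Hom(G,\T)\bigr)[\Lambda],
\end{equation}
and their commutators define an alternating form $\omega\colon P\times P\to\T$. A \emph{Pauli code} is a submodule $L\subset P$ with $L=L^\perp$. Once the phases of the stabilizers are chosen, it has a unique ground state $\rho$ on the infinite lattice. The unit cell may be that of any sublattice $m\Lambda$, and passing to such a sublattice is called \emph{coarse-graining}.

Let $L^*$ be the module of syndromes of finite support, and let $\partial\colon P\to L^*$ be the syndrome map. The \emph{module of point charges} is
\begin{equation}
E=L^*/\partial P .
\end{equation}
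Suppose that $d=3$. After a change of coordinates, $E$ is finitely generated over $S=\Z[z^{\pm1}]$. We then call the $z$-axis \emph{admissible}. Any finite set of codes has a common admissible axis. A charge can then be pushed to infinity along any horizontal coordinate ray, at the price of spreading vertically. Let $t_1,t_2,t_3$ be semi-infinite Pauli operators along the directions $+x,+y,-x$ which create the same syndrome, of class $e\in E$. The T-junction formula
\begin{equation}\label{eq:spin-intro}
\theta(e)=\omega(t_1,t_2)+\omega(t_2,t_3)+\omega(t_3,t_1)
\end{equation}
defines a translation-invariant quadratic form $\theta\colon E\to\T$, the \emph{topological spin}.

We next describe the equivalences between states. Write $\A$ for the algebra of quasi-local observables of a spin system, $\A_Y$ for the observables supported in $Y$, and $Y^{+r}$ for the $r$-neighborhood of $Y$ in the maximum norm. A $*$-isomorphism $\alpha$ between two such algebras is \emph{almost local} if there is a function $f$, decaying faster than every power, with the following property. For every finite $Y$ and every $O$ supported in $Y$, the operator $\alpha(O)$ lies within $|Y|f(r)\|O\|$ of an operator supported in $Y^{+r}$, and the same holds for $\alpha^{-1}$. If $f(r)=0$ for large $r$, we call $\alpha$ a \emph{quantum cellular automaton} (QCA). Finite-depth circuits, finite-time evolutions under short-range Hamiltonians, and the spectral flow along a uniformly gapped path are almost local \cite{BMNS,NSY}. \emph{Ancillas} are periodic arrays of qudits in a product state.

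\begin{maintheorem}\label{thm:A}
Let $\rho$ and $\rho'$ be the states of two Pauli codes on $\Z^3$, and choose an axis admissible for both. The following conditions are equivalent.
\begin{enumerate}[(i)]
\item After adding ancillas, $\rho'=\rho\circ\alpha$ for an almost local isomorphism $\alpha$.
\item After adding ancillas, $\rho'=\rho\circ\alpha$ for a QCA $\alpha$.
\item There are states $\iota,\iota'$, each obtained from a product state by a QCA, such that $\rho\otimes\iota$ and $\rho'\otimes\iota'$ are related by a finite-depth circuit.
\item There is an isomorphism of groups $E\to E'$ which carries $\theta$ to $\theta'$ and commutes with the translations in $m\Lambda$ for some $m\ge1$.
\end{enumerate}
\end{maintheorem}

The transformations in (i)--(iii) are not assumed to be Clifford or to commute with any translation. Non-Clifford transformations cannot be avoided. For example, the stabilizers $X^2,Z^2$ of a four-level qudit do not span a direct summand of $P$, although their state is a product state.

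Condition (iv) contains no data about loop excitations. These are present whenever $E$ has a nonzero finite submodule, and part of the theorem is that their fusion and statistics are forced.

The implication from (iv) to (ii) rests on a result valid in all dimensions. In Section~\ref{sec:complex} we attach to a Pauli code a quadratic Poincar\'e complex over $R$, its \emph{quadratic defect complex}, whose cohomology consists of the charge modules.

\begin{maintheorem}\label{thm:B}
Let $d\geq1$. If two Pauli codes on $\Z^d$ have quadratic defect complexes which are isometric after coarse-graining, then their states are related by a QCA after adding ancillas. In particular, if all charge modules of a code vanish, then its state, with ancillas, is obtained from a product state by a QCA.
\end{maintheorem}

Let $E^\vee$ be the module of characters $\chi\colon E\to\T$ such that, for each $e$, we have $\chi(z^je)=0$ for large $|j|$. We will see that the polarization of $\theta$ maps $E$ onto $E^\vee$, and that its kernel is the submodule of fully mobile charges. This duality is not the only constraint on the pair $(E,\theta)$.

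\begin{maintheorem}\label{thm:C}
There is a finitely generated $\Z[\Z^3]$-module $E$, killed by a power of $2$, on which $x$ and $y$ act trivially, and an invariant quadratic form $\theta\colon E\to\T$ whose polarization identifies $E$ with $E^\vee$, such that $(E,\theta)$ is not the module of point charges with spin of any Pauli code, even after coarse-graining.
\end{maintheorem}

Three questions are not settled here. We do not describe exactly which pairs $(E,\theta)$ occur. We do not decide when the invertible states in (iii) can be removed. For $d\geq4$ we prove no converse to Theorem~\ref{thm:B}.

The paper is arranged as follows. Section~\ref{sec:codes} introduces codes and the topological spin. Section~\ref{sec:cond} shows that condensing a suitable family of stabilizers is an equivalence of states. Section~\ref{sec:complex} constructs the quadratic defect complex and proves Theorem~\ref{thm:B}. Section~\ref{sec:three} shows that in three dimensions this complex is determined by $(E,\theta)$, and proves Theorem~\ref{thm:C}. Section~\ref{sec:invariance} treats almost local isomorphisms and completes the proof of Theorem~\ref{thm:A}. Appendix~\ref{app} replaces the resulting isomorphism of charge modules by a periodic one.

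\subsection{Motivation from physics}\label{sec:physics}

The description of stabilizer codes by modules over Laurent rings is due to Haah \cite{Ha13}. In two dimensions, codes on qudits of prime dimension are stacks of toric codes \cite{Bom,Ha21}. Composite dimensions give a larger class of anyon theories \cite{Ell,RY25}. In three dimensions there are infinitely many superselection sectors as soon as some charge has restricted mobility. Their fusion and statistics were proposed as a description of fracton order in \cite{PH}, and fracton self-statistics were introduced in \cite{STSH}. For composite qudits the mobile charges need not split off from the fractons, which leads to the hybrid orders of \cite{TJV}. Theorem~\ref{thm:A} applies to every Pauli code in these families. It says that a single exchange process, performed around a single generic axis, detects all the statistical information which distinguishes their phases.

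The question of how far charge modules determine a code was left open in \cite{RY24}. Song \cite{Song} proved that a CSS code whose $X$- or $Z$-excitations lie in one homological degree is determined by them up to translation-invariant Clifford circuits, under a hypothesis which always holds for prime qudits. Prime-qudit CSS codes with finitely many excitation types are decoupled into toric codes in \cite{LiW,HWSG}. Yang and Yu \cite{YY} classify mobile prime-qudit codes up to gapped interfaces, using quadratic Poincar\'e complexes and surgery. Geiko and Shuklin \cite{GS} classify codes without charges modulo condensation and stabilization. Each of these results restricts the class of codes and uses a Clifford or algebraic equivalence relation.

The idea of describing a code by a self-dual complex is not ours. It appears in \cite{YY,RY26}, and in the braided fusion complexes of Shirley, Wickenden, Yang, Beaudry and Hermele \cite{SWYBH}. What we add is that such a complex determines the state up to a QCA, that in three dimensions it reduces to $(E,\theta)$, and that this pair is an invariant of the gapped phase. The QCAs of Section~\ref{sec:cond} extend the construction from locally flippable separators in \cite{HFH}, which was used to disentangle particular composite-qudit models in \cite{Sem}. The comparison of two codes in Section~\ref{sec:complete} is modeled on the comparison of minimal nondegenerate extensions of braided categories \cite{LKW,JFR}. The Arf invariant which appears there plays the role of the anomaly of fermionic loops in the presence of a fermionic charge \cite{FHH}. Section~\ref{sec:invariance} builds on the hopping argument of \cite{LW,KL}; compare \cite{CNN} for the stability of superselection sectors in two dimensions.

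When $x$ and $y$ act trivially, $(E,\theta)$ is a planon-only theory in the sense of Wickenden, Shirley, Beaudry and Hermele \cite{WSBH}. They call it perfect if $E\cong E^\vee$, and they conjecture that perfect theories are physically realizable. Theorem~\ref{thm:C} shows that this fails within the class of Pauli codes. It makes no assertion about other Hamiltonians.

\section{Codes, charges and spin}\label{sec:codes}

\subsection{Modules and forms}

Modules are finitely generated over $R$ unless the context shows otherwise. A module is \emph{torsion} if it is killed by a positive integer. After coarse-graining we write $\Lambda$ and $R$ again for $m\Lambda$ and its group ring. An object is \emph{periodic} if it is invariant under some $m\Lambda$, and a class \emph{dies} if it becomes zero after coarse-graining.

Complexes are graded cohomologically, and $X[-i]$ is the module $X$ placed in degree $i$. The ring $R$ is regular and its finitely generated projective modules are stably free. Hence every bounded complex of modules has a \emph{free model}, that is, a quasi-isomorphic bounded complex of free modules.

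A character $\chi\colon A\to\T$ is \emph{localized} if, for each $a\in A$, we have $\chi(x^\lambda a)=0$ for all but finitely many $\lambda$. Localized characters form $A^*=\Hom_R(\overline A,\T[\Lambda])$, where the bar inverts translations. A \emph{form} on $A\times A'$ is a translation-invariant biadditive map to $\T$ which is localized in each variable. We write $h^t$ for the transpose of $h$. Every alternating form on a free module is $h-h^t$ for some form $h$, as one sees by ordering a $\Z$-basis in a translation-invariant way.

Let $\D C=\RHom_R(\overline C,\T[\Lambda])$ and $\D^iC=H^i\D C$. If $C$ has torsion cohomology, then $\D C\simeq\RHom_R(\overline C,R)[1]$, and so $\D\D C\simeq C$. If a module $A$ is killed by $N$, then $\D^iA=\Ext^i_{R/N}(\overline A,R/N)$. None of these constructions is changed by coarse-graining.

\begin{defn}
A torsion module $K$ is \emph{full} if $\D^iK=0$ for all $i>0$.
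\end{defn}

Equivalently, $K$ is the cokernel of a square matrix over $R$ which is invertible over $\mathbb Q[\Lambda]$. Free $R/N$-modules are full. If $K$ is full, then so is $K^*$, and $K^{**}=K$. Extensions of full modules and kernels of surjections between them are full.

\subsection{Codes and their states}

A \emph{generalized code} is a triple $(P,\omega,L)$, where $P$ is a torsion module, $\omega$ is an alternating form with zero radical, and $L=L^\perp$ is a submodule. We put $Q=P/L$ and $\partial a=\omega(\cdot,a)|_L$. For a Pauli code, $\omega$ identifies $P$ with $P^*$ and $L$ with $Q^*$, and $E\cong\D^1Q$. The modules $\D^iQ$, $i\geq1$, are the \emph{charge modules}. They satisfy
\begin{equation}\label{eq:dim}
\dim\D^iQ\le d-i-1,\qquad \D^iQ=0\ \text{ for } i\geq d,
\end{equation}
because $Q$ embeds in a free $R/N$-module \cite{RY24,RY25}.

Write $\ee(t)=e^{2\pi it}$. Choose a free module $F$ mapping onto $P$, and write the pullback of $\omega$ as $h-h^t$. The algebra $\A(P)$ is spanned by unitaries $W(a)$, $a\in F$, with
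\begin{equation}\label{eq:weyl}
W(a)W(c)=\ee(h(a,c))W(a+c),
\end{equation}
where the central elements $W(a)$, $a\in\ker(F\to P)$, are set equal to scalars. Up to a phase, $W(a)$ depends only on the image of $a$ in $P$. The algebra is simple, since $\omega$ has no radical. The operators $W(\ell)$, $\ell\in L$, can be rescaled to a homomorphism $\ell\mapsto\hat\ell$. For every character $s$ of $L$ there is exactly one state $\rho_s$ with $\rho_s(\hat\ell)=\ee(s(\ell))$. It is pure and vanishes on $W(a)$ for $a\notin L$. The state of the code is $\rho=\rho_0$.

A $*$-isomorphism $\Theta\colon\A(P)\to\A(P')$ is \emph{bounded} if for each $a\in P$ there is a finite set $\Sigma\subset P'$ such that $\Theta(W(x^\lambda a))$ lies in the span of $W(x^\lambda\Sigma)$ for all $\lambda$, and if the same holds for $\Theta^{-1}$. It is enough to check this on generators. Between Pauli codes, bounded isomorphisms are exactly the QCAs.

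Two generalized codes are \emph{equivalent} if, after adding ancillas, a bounded isomorphism carries one state to the other. The choices made above affect $(\A(P),\rho)$ only by a rescaling of the operators $W(a)$, which is a bounded isomorphism. For a full module $K$, let $\mathcal H(K)$ be the generalized code on $K\oplus K^*$ with the hyperbolic form and stabilizer module $K$. If $K$ is free over $R/N$, its state is a product state.

\subsection{Topological spin}\label{sec:spin}

In this subsection $d=3$ and $R=\Z[x^{\pm1},y^{\pm1},z^{\pm1}]$.

\begin{lem}
Let $E$ be a torsion module of dimension at most one. Then $E$ is finitely generated over $\Z[x^{\pm\lambda}]$ for all $\lambda\in\Lambda$ outside a finite union of planes.
\end{lem}

\begin{proof}
It suffices to treat a one-dimensional domain $R/\mathfrak p$ of positive characteristic. Only finitely many valuations $v$ of its function field are nonzero on some monomial, and each defines a nonzero functional on $\Lambda$. Suppose that $v(x^\lambda)\neq0$ for all of them. Then every valuation ring containing $x^{\pm\lambda}$ contains all monomials. The monomials are therefore integral over $\Z[x^{\pm\lambda}]$.
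\end{proof}

By \eqref{eq:dim}, admissible axes exist. Let $E$ be any module which is finitely generated over $S=\Z[z^{\pm1}]$. The Cayley--Hamilton theorem, applied to $x$ and to $x^{-1}$, gives a monic polynomial $f_x\in S[x]$ with constant term $1$ which kills $E$. Define $f_y\in S[y]$ in the same way. Let $v_1=(1,0,0)$, $v_2=(0,1,0)$, $v_3=(-1,0,0)$, and set
\begin{equation}
\mathcal R_i=R\otimes_{S[\xi_i^{\pm1}]}S((\xi_i)),\qquad \xi_i=x^{v_i}.
\end{equation}
These are flat $R$-algebras. Each of them inverts $f_x$ or $f_y$, so $E\otimes\mathcal R_i=0$.

\begin{defn}
A \emph{hopping system} for $E$ is an exact sequence
\[
F^{-1}\xrightarrow{\,d\,}F^0\xrightarrow{\,d\,}F^1\longrightarrow E\longrightarrow0,
\]
with an alternating form $\beta$ on $F^0$ and a form $g$ on $F^{-1}\times F^1$ such that $\beta(d\ell,a)=g(\ell,da)$. For $s\in F^1$ of class $e$, choose $t_i\in F^0\otimes\mathcal R_i$ with $dt_i=s$, and put
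\begin{equation}\label{eq:spin}
\theta(e)=\beta(t_1,t_2)+\beta(t_2,t_3)+\beta(t_3,t_1).
\end{equation}
A form on $F^0$ is \emph{null} if it equals $\chi(a,da')-\chi(a',da)$ for a form $\chi$ on $F^0\times F^1$.
\end{defn}

Each pairing in \eqref{eq:spin} is a finite sum. Indeed, forms have finite range, the $t_i$ run off in different horizontal directions, and each $t_i$ has finitely many terms over a bounded horizontal region. A code gives the hopping system $L\to P\to L^*$ with $\beta=\omega$ and $g$ the evaluation, and this is the meaning of \eqref{eq:spin-intro}.

\begin{lem}\label{lem:spin}
Formula \eqref{eq:spin} defines an invariant quadratic form on $E$. It is additive in $(\beta,g)$, is compatible with pulling back along maps of exact sequences, and vanishes if $\beta$ is null. Its polarization $b$ maps $E$ into $E^\vee$.
\end{lem}

\begin{proof}
By flatness, $t_1$ is unique up to $d\ell$ with $\ell\in F^{-1}\otimes\mathcal R_1$. Such a change adds $\beta(d\ell,t_2)-\beta(d\ell,t_3)=g(\ell,s)-g(\ell,s)=0$. The same holds for $t_2$ and $t_3$. Replacing $s$ by $s+da$ and each $t_i$ by $t_i+a$ changes nothing, because $\beta$ is alternating. If $\beta$ is null, then $\beta(t_i,t_j)=\chi(t_i,s)-\chi(t_j,s)$, and the three terms cancel. Only finitely many terms of the strings contribute to $b(e,z^je')$, independently of $j$, so it vanishes for large $|j|$. The remaining assertions are immediate.
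\end{proof}

We denote by $M\subset E$ the largest finite submodule of a torsion module $E$ as above. It consists of the elements with finite orbit under $z$, and its elements are the \emph{mobile charges}. The last assertion of Lemma~\ref{lem:spin} gives $b(M,\cdot)=0$.

\section{Condensation}\label{sec:cond}

In this section $d$ is arbitrary. For composite qudits, a locally flippable family of stabilizers need not span a direct summand of $P$. We split it off by a nonlinear change of variables, which generalizes writing an element of $\Z/4$ as two binary digits.

\begin{prop}\label{prop:cond}
Let $(P,\omega,L)$ be a generalized code, and let $K\subset L$ be a full submodule such that $P\to K^*$ is surjective. Then $(K^\perp/K,\omega,L/K)$ is a generalized code. There is a bounded isomorphism
\[
\Theta\colon \A(K^\perp/K)\otimes\A(K\oplus K^*)\longrightarrow\A(P)
\]
under which the state of $L$ is the product of the states of $L/K$ and $\mathcal H(K)$.
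\end{prop}

\begin{proof}
If $a\in K^{\perp\perp}$, then $\omega(a,\cdot)$ is a localized character of $P/K^\perp=K^*$. It is given by an element of $K^{**}=K$, so $a\in K$. This proves the first assertion.

Let $F\to P$ be the free cover used in \eqref{eq:weyl}. We first assign to every character $\xi$ of $K$ a locally finite formal sum $\sigma(\xi)$ of elements of $F$, with
\begin{equation}\label{eq:section}
\omega(k,\sigma(\xi))=\xi(k)\quad(k\in K),\qquad\sigma(0)=0 .
\end{equation}
Write $K$ as the cokernel of $A\colon R^n\to R^n$, with $A$ invertible over $\mathbb Q[\Lambda]$. Let $\epsilon_{\lambda,j}$ be the coordinate functionals on $R^n$. Then $\kappa_{\lambda,j}=\epsilon_{\lambda,j}\circ A^{-1} \bmod\Z$ is a localized character of $K$. Choose $a_j\in F$ with $\omega(\cdot,a_j)|_K=\kappa_{0,j}$. Lift $\xi$ to $\tilde\xi\colon R^n\to\mathbb Q$ by taking values in $[0,1)$ on the monomial basis. Then $\tilde\xi\circ A=\sum\nu_{\lambda,j}\epsilon_{\lambda,j}$ with integer coefficients, so $\xi=\sum\nu_{\lambda,j}\kappa_{\lambda,j}$. Put $\sigma(\xi)=\sum\nu_{\lambda,j}x^\lambda a_j$. The map $\sigma$ commutes with translations, and $\nu_{\lambda,j}$ depends only on the values of $\xi$ near $\lambda$.

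The operators $\hat k$, $k\in K$, span the algebra of locally constant functions of $\xi$, with $\hat k=\ee(\xi(k))$. The operator $W(a)$ shifts $\xi$ by $\omega(\cdot,a)|_K$. For $b\in F$ lying over $K^\perp$ and for $\kappa\in K^*$, define
\begin{align}
\widetilde W(b)&=W(b)\,\ee\bigl(\omega(\sigma(\xi),b)\bigr),\\
X(\kappa)&=W(c)\,\ee\bigl(-h(c,\sigma(\xi))\bigr),\qquad c=\sigma(\xi+\kappa)-\sigma(\xi)\in F .
\end{align}
The second expression depends on finitely many coordinates of $\xi$. It stands for the sum over their values, with the corresponding spectral projections placed on the right.

The operators $\widetilde W(b)$ commute with functions of $\xi$ and multiply like the $W(b)$. By \eqref{eq:section}, the modified operator corresponding to $\hat k$ is $1$. They therefore represent $\A(K^\perp/K)$.

The unitary $X(\kappa)$ shifts $\xi$ by $\kappa$. Let $c'=\sigma(\xi+\kappa+\kappa')-\sigma(\xi+\kappa)$. The identity
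\[
h(c',c)-h(c',\sigma(\xi)+c)-h(c,\sigma(\xi))=-h(c'+c,\sigma(\xi))
\]
gives $X(\kappa')X(\kappa)=X(\kappa'+\kappa)$. So the $\hat k$ and the $X(\kappa)$ represent $\A(K\oplus K^*)$. Finally, $X(\kappa)$ commutes with $\widetilde W(b)$, because the change $\omega(c,b)$ in the exponent of $\widetilde W(b)$ cancels the commutator of $W(b)$ and $W(c)$.

We have defined a homomorphism $\Theta$, and it is injective because its source is simple. Let $a\in F$ and $\kappa=\omega(\cdot,a)|_K$. On each of finitely many spectral subspaces, $a-c$ lies over $K^\perp$, and $W(a)$ is the product of $\widetilde W(a-c)$, $X(\kappa)$ and a function of $\xi$. Thus $\Theta$ is surjective. All these formulas involve the same finite sets of Pauli operators, up to translation, for all translates of a given element. Hence $\Theta$ is bounded. In the state $\rho$ we have $\xi=0$, where $\widetilde W(b)=W(b)$. So $\rho\circ\Theta$ is fixed by the stabilizers of $L/K$ and of $\mathcal H(K)$, and these determine it.
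\end{proof}

\begin{prop}\label{prop:trivial}
For every full module $K$, the code $\mathcal H(K)$ is equivalent to the zero code. Consequently, the codes $(P,L)$ and $(K^\perp/K,L/K)$ of Proposition~\ref{prop:cond} are equivalent.
\end{prop}

\begin{proof}
Equivalence classes form a commutative monoid under stacking. Let $0\to K_1\to K_0\to K\to0$ be an exact sequence of full modules. Condensing $K_1$ in $\mathcal H(K_0)$ gives
\[
[\mathcal H(K_0)]=[\mathcal H(K)]+[\mathcal H(K_1)].
\]
Taking $K_0$ free over $R/N$ shows that $[\mathcal H(K)]$ is invertible. We obtain a homomorphism from the Grothendieck group of full modules to the group of invertible classes.

Every torsion module has a finite resolution by full modules. By the resolution and d\'evissage theorems \cite{Qui}, this Grothendieck group is $\bigoplus_pK_0(\F_p[\Lambda])$. It is generated by the modules $\F_p[\Lambda]$, whose states are product states.
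\end{proof}

\section{The quadratic defect complex}\label{sec:complex}

\subsection{Quadratic complexes}

Let $F$ be a bounded complex of free modules. Let $\B(F)$ be the chain complex whose term of degree $k$ is the sum of the groups of forms on $F^i\times F^j$ with $i+j=k$. Then $H_k\B(F)$ is the group of derived morphisms $F\to\D F[-k]$. The group $C_2$ acts on $\B(F)$ by $\tau h=-(-1)^{ij}h^t$. Write
\[
\Psi(F)=\B(F)_{hC_2},\qquad \tate(F)=\B(F)^{tC_2}
\]
for the homotopy orbits and the Tate complex. These are contravariant homotopy functors, and we apply them to other complexes through free models. There is an exact sequence
\begin{equation}\label{eq:norm}
H_1\tate(F)\longrightarrow H_0\Psi(F)\longrightarrow H_0\B(F)^{hC_2}.
\end{equation}

A \emph{quadratic structure} is a class $q\in H_0\Psi(F)$. It is represented by forms $\psi_s\in\B(F)_{-s}$, $s\geq0$, and its \emph{symmetrization} is the cycle $(1+\tau)\psi_0$. The symmetrization has an alternating component $\beta$ on $F^0\times F^0$. Up to sign, its component $g$ on $F^{-1}\times F^1$ satisfies $\beta(d\ell,a)=g(\ell,da)$. Changing the representative of $q$ changes the symmetrization by the boundary of an element $(1+\tau)\chi$, and hence changes $\beta$ by a null form.

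If $F$ has torsion cohomology and the symmetrization is a quasi-isomorphism $F\to\D F$, we call $(F,q)$ a \emph{Poincar\'e complex}. An \emph{isometry} is a quasi-isomorphism preserving $q$. Replacing $\T$ by $\Z[1]$ identifies such complexes with $(-1)$-dimensional skew-quadratic Poincar\'e complexes in the sense of Ranicki. Each therefore has a cobordism class in the quadratic $L$-group $L_1(R)$, and this class is compatible with coarse-graining. We use three standard facts.

\begin{enumerate}[(S1)]
\item (Surgery \cite{Ran80}; see also \cite{Nine}.) Let $(C,q)$ be a Poincar\'e complex and $X\to C$ a map along which $q$ pulls back to zero. A choice of nullhomotopy gives complexes
\[
C^X=\fib(C\to\D X),\qquad C_X=\cone(X\to C^X),
\]
and a Poincar\'e structure on $C_X$ which is cobordant to $(C,q)$. The structures of $C$ and $C_X$ have the same pullback to $C^X$. The same holds over $\Z$, in every dimension and without the torsion hypothesis.
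\item $L_1(\Z)=0$, and the Arf invariant is an isomorphism $L_2(\Z)\cong\Z/2$.
\item (\cite{Sha,Ran92}.) The product with the symmetric Poincar\'e complex of the torus $T^3$ is an injective homomorphism $L_2(\Z)\to L_1(\Z[\Z^3])$.
\end{enumerate}

\begin{lem}\label{lem:tate}
The functor $\tate$ preserves exact triangles. For a free module $F^0$, the group $H_0\tate(F^0)$ is the group of skew forms modulo alternating forms. If $F^0\to X$ is a free cover of a module, then every class in the kernel of $H_0\tate(X)\to H_0\tate(F^0)$ dies.
\end{lem}

\begin{proof}
For a degreewise split extension of complexes, $\tau$ permutes the cross terms in $\B$ freely. They do not contribute to $\tate$, which proves the first assertion.

The group $\B(F^0)$ is a sum of copies of $\T$, indexed by the $\Lambda$-orbits of pairs of monomial basis vectors. The involution permutes these freely, except for the diagonal pairs, on which it acts by $-1$. Thus $H_k\tate(F^0)$ vanishes for odd $k$. For even $k$ it consists of skew forms modulo alternating ones, and $\gamma\mapsto(a\mapsto\gamma(a,a))$ identifies it with $\Hom_R(F^0,\Z/2)$.

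Extend $F^0$ to a finite free resolution $F$ of $X$, and filter it by degree. In the resulting spectral sequence, $H_0\tate(X)$ is assembled from subquotients of $\Ext^s_R(X,\Z/2)$ with $s$ even. The term $s=0$ is the restriction to $F^0$. Passing to the colimit over coarse-grainings, it remains to show that $\Ext^s$ dies for $s\geq2$.

The colimit of $\Ext^\bullet$ is the cohomology of the complex of periodic linear functionals on $F/2F$. The complex $F/2F$ has cohomology only in degrees $0$ and $-1$. It therefore suffices that taking periodic functionals is exact on $\F_2[\Lambda]$-modules. Let $A\subset A'$ be such modules, and consider a functional on $A$ which kills $IA$, where $I=(x_1^m-1,\dots,x_d^m-1)$. By the Artin--Rees lemma it kills $A\cap I^jA'$ for large $j$. So it extends to the finite module $A'/I^jA'$, on which every functional is periodic.
\end{proof}

\subsection{The complex of a code}

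\begin{prop}\label{prop:defect}
Let $(P,\omega,L)$ be a Pauli code. After coarse-graining, there is a quadratic structure on $P$ which has symmetrization $\omega$, restricts to zero on $L$, and has class zero in $L_1(R)$.
\end{prop}

\begin{proof}
Start from the on-site structure defined by the evaluation pairing between $G$ and its dual. The complex $\B(L)$ lies in degrees $\leq0$, so $H_0\B(L)^{hC_2}$ is the group of skew forms on $L$. Since $\omega$ vanishes on $L$, the restricted structure comes from $H_1\tate(L)$ by \eqref{eq:norm}. Consider the exact sequence
\[
H_1\tate(P)\to H_1\tate(L)\to H_0\tate(Q)\to H_0\tate(P).
\]
A free cover of $Q$ factors through $P$, so the kernel of the last map dies by Lemma~\ref{lem:tate}. After coarse-graining we can therefore correct the structure on $P$ by a class from $H_1\tate(P)$, so that it vanishes on $L$. The symmetrization is unchanged.

Now $P=P_0[\Lambda]$, where $P_0$ is the finite Pauli group of the enlarged cell modulo phases. The complex $\B(P)$ is the direct sum of its parts of displacement $\lambda\in\Lambda$, and $\tau$ exchanges $\lambda$ with $-\lambda$. Only the on-site part contributes to $\tate(P)$. Hence the corrected structure is induced from $P_0$, and its class comes from $L_1(\Z)=0$.
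\end{proof}

\begin{defn}
A \emph{quadratic defect complex} of a Pauli code is a Poincar\'e complex $(\F,q)$ obtained by surgery on $L\to P$, for a structure as in Proposition~\ref{prop:defect}.
\end{defn}

Explicitly,
\begin{equation}\label{eq:F}
\F=\fib(Q\to\D L).
\end{equation}
This is the two-sided complex of \cite{RY26}, up to quasi-isomorphism. Its cohomology lies in positive degrees, with $H^1\F=E$ and $H^i\F\cong\D^iQ$ for $i\ge1$. Its class in $L_1(R)$ is zero. The triangle $L\to\D Q\to\D\F$ shows that the projection $\F\to Q$ induces isomorphisms on $\D^i$ for $i\geq1$.

The next lemma recovers the commutation relations from $q$.

\begin{lem}\label{lem:chain}
Let $F\to\F$ be a map from a bounded complex of free modules, and let $\beta$ be the alternating form on $F^0$ given by a representative of the pullback of $q$. There is a map $u\colon F^0\to P$ such that $u \bmod L$ represents the composite $F\to\F\to Q$, and $u^*\omega-\beta$ is null.
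\end{lem}

\begin{proof}
Pull back the triangle $L\to P^L\to\F$ to $F$, and represent the result by a degreewise split extension $0\to F_L\to\widetilde F\to F\to0$, where $F_L$ is a free resolution of $L$. Then $\widetilde F^1=F^1$. The map $\widetilde F\to P^L\to P$ is represented by a map $\tilde u\colon\widetilde F^0\to P$. By (S1), the pullbacks of $\omega$ and of $\beta$ to $\widetilde F^0$ differ by $\chi(a,da')-\chi(a',da)$, for a form $\chi$ on $\widetilde F^0\times F^1$. Restrict $\tilde u$ and $\chi$ along a splitting $F^0\to\widetilde F^0$.
\end{proof}

\subsection{From complexes to states}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Coarse-grain so that the two defect complexes are isometric, and let $F$ be a common free model. Lemma~\ref{lem:chain} gives maps $u\colon F^0\to P$ and $u'\colon F^0\to P'$ with
\[
u'^*\omega'-u^*\omega=h-h^t,\qquad h(\cdot,dF^{-1})=0 .
\]
Put $X_0=F^0/dF^{-1}$. Since $F$ is exact in degrees $\leq0$, the module $X_0$ embeds in $F^1$, and $\D^iX_0=\D^iF$ for $i\geq1$. So the maps $X_0\to Q$ and $X_0\to Q'$ induce isomorphisms on $\D^i$ for $i\geq1$.

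We first replace $X_0$ by a torsion module. The complex $F\otimes\mathbb Q$ is contractible, so $X_0\otimes\mathbb Q$ is stably free over $\mathbb Q[\Lambda]$. After adding a contractible summand to $F$ in degrees $0,1$, we may assume it free. Let $N$ kill $P$, $P'$ and $h$. Choose a $\mathbb Q[\Lambda]$-basis inside $NX_0$, let $X_1$ be its $R$-span, and put $X=X_0/X_1$. Every map $\overline X_1\to\T[\Lambda]$ lifts to $\mathbb Q[\Lambda]$ and then extends to $\overline X_0$. Hence $\D^iX\cong\D^iX_0$ for $i\geq1$. The maps to $Q$ and $Q'$, and the second argument of $h$, factor through $X$.

Next we add ancillas. Add $\mathcal H(F^0/N)$ to the first code, and replace $u(a)$ by $(u(a),a,h(\cdot,a))$. With the appropriate sign convention for the hyperbolic form, this makes $u^*\omega=u'^*\omega'$. Call this form $\beta$. Choose a free module $V$ over some $R/N'$ which maps onto $X^*$. Add $\mathcal H(V)$ to both codes, and give $u$ and $u'$ the additional component $F^0\to X\to V^*$. This does not change $\beta$, and it makes $L\to X^*$ and $L'\to X^*$ surjective. The maps from $X$ to $Q$ and $Q'$ still induce isomorphisms on $\D^i$ for $i\geq1$, since only full summands were added.

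Let $C$ be the cone of $X\to Q$. By what we have arranged, $\D C$ is the single module $K=\ker(L\to X^*)$. Then $C\simeq\D K$ has no cohomology in negative degrees. So $C$ is a module, and both $C$ and $K=C^*$ are full. We have $C=P/J$ with $J=u(F^0)+L$. Thus $P\to K^*=C$ is surjective and $K^\perp=J$. By Proposition~\ref{prop:trivial}, the first code is equivalent to $(J/K,L/K)$.

The module $J/K$ is the quotient of $F^0\oplus X^*$ by the radical of the form
\[
\bigl((a,\chi),(a',\chi')\bigr)\longmapsto\beta(a,a')+\chi(a')-\chi'(a),
\]
and $L/K$ is the image of $X^*$. This description involves only $F^0$, $X$ and $\beta$. The second code is therefore equivalent to the same generalized code.

If all charge modules vanish, then $\F\simeq0$, as for the zero code. This gives the last assertion.
\end{proof}

\section{Three dimensions}\label{sec:three}

From now on $d=3$, and the $z$-axis is admissible.

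\subsection{Quadratic structures on point charges}

Let $E$ be a torsion module which is finitely generated over $S$. Let $F$ be a free resolution of $E[-1]$, in degrees $\leq1$. A quadratic structure $q$ on $F$ gives a hopping system for $E$. By Lemma~\ref{lem:spin}, its spin $\theta_q$ depends only on $q$, additively.

\begin{lem}\label{lem:plaquette}
We have $\D^iE=0$ for $i<2$, and $\D^2E\cong E^\vee$. Under this isomorphism, the map $E\to\D^2E$ induced by the symmetrization of $q$ is, up to sign, the polarization of $\theta_q$.
\end{lem}

\begin{proof}
Let $A$ be an $R$-module which is finitely generated and free over $S$. The cellular chains $C_2\to C_1\to C_0$ of the square lattice $\Z^2$ with coefficients in $A$, with the diagonal action of $\Lambda$, form a free resolution of $A$. The dual complex consists of the finitely supported cochains with coefficients in $A^\vee$. Hence $\D A\simeq A^\vee[-2]$, the isomorphism being summation over plaquettes.

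Every module which is finitely generated over $S$ is a quotient of such an $A$, namely a sum of copies of $R/(f_x,f_y)$. The long exact sequence gives the vanishing of $\D^0$ and then of $\D^1$ on all these modules. So $\D^2$ is left exact on them, and $\D^2E=E^\vee\subset A^\vee$.

To prove the last assertion we may pull back the hopping system to the resolution $C_\bullet$ of $A$. For $e\in A$, let $t_i$ be the ray in direction $v_i$ with constant coefficient $-e$, so that $dt_i=e[0]$. Define $t_i'$ in the same way from $e'$. The three rays cut the plane into sectors, and $t_{i+1}-t_i$ is the boundary of the sector $\Sigma_i$ between them, taken with coefficient $e$. This sector diverges from the third ray, so
\[
\beta(t_{i+1}-t_i,\,t'_{i+2})=\sum_{\square\subset\Sigma_i}g(e\square,e'[0]).
\]
Summed over $i\in\Z/3$, the left sides give the polarization $b(e,e')$, and the right sides give the sum over all plaquettes.
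\end{proof}

\begin{prop}\label{prop:detect}
If $\theta_q=0$, then $q$ dies.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:plaquette}, $H_k\B(F)=0$ for $k>0$, and $H_0\B(F)=\Hom_R(E,E^\vee)$. Hence $H_0\B(F)^{hC_2}$ embeds in $\Hom_R(E,E^\vee)$, and the image of $q$ there is zero.

Choose a chain bounding that image. Since $\B(F)$ vanishes in degrees above $2$, it consists of $\mu\in\B(F)_1$ and $\gamma\in\B(F)_2$ with
\begin{equation}\label{eq:bound}
(1+\tau)\psi_0=d\mu,\qquad(1-\tau)\mu=\pm d\gamma,\qquad(1+\tau)\gamma=0 .
\end{equation}
Here $\gamma$ is a skew form on $F^1$. Together with the $\psi_s$, these data represent a class in $H_1\tate(F)$ which maps to $q$. Its restriction to the subcomplex $F^1[-1]$ is the class of $\gamma$ modulo alternating forms.

The second equation in \eqref{eq:bound} expresses one of the two components of $\mu$ in terms of the other and $\gamma$. The first then shows that $\beta(a,a')$ equals $\pm\gamma(da,da')$ plus a null form. For $s\in F^1$ of class $e$, we obtain
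\[
\theta_q(e)=\pm3\gamma(s,s)=\gamma(s,s),
\]
since $2\gamma(s,s)=0$. So $\gamma$ is alternating. Our class thus lies in the kernel of $H_1\tate(F)=H_0\tate(E)\to H_0\tate(F^1)$, and it dies by Lemma~\ref{lem:tate}.
\end{proof}

Now let $(\F,q)$ be a quadratic defect complex. By \eqref{eq:dim}, its cohomology consists of $H^1\F=E$ and a finite module $H^2\F$. There is a canonical map $E[-1]\to\F$.

\begin{lem}\label{lem:structure}
The restriction of $q$ to $E[-1]$ has spin $\theta$. The dual map $\F\simeq\D\F\to\D(E[-1])$ is bijective on $H^2$. On $H^1$ it is the polarization $E\to E^\vee$, up to sign, and this map is surjective with kernel $M$. Moreover, $|H^2\F|=|M|$.
\end{lem}

\begin{proof}
By \eqref{eq:F}, $E[-1]$ is represented by the two-term complex $Q\to L^*$. The map $u$ of Lemma~\ref{lem:chain} therefore extends to a map from a free resolution of $E$ to the sequence $L\to P\to L^*$, inducing the identity of $E$. Lemma~\ref{lem:spin} gives the first assertion.

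The fiber of $\F\to\D(E[-1])$ is $\D(H^2\F[-2])$. For a finite module $H$, the complex $\D H$ is the Pontryagin dual of $H$ placed in degree $3$. So the fiber is a finite module of order $|H^2\F|$ in degree $1$. The long exact sequence shows that the map is bijective on $H^2$, and surjective on $H^1$ with a kernel of that order. This kernel is finite, and it contains $M$ by Lemmas~\ref{lem:plaquette} and~\ref{lem:spin}. It therefore equals $M$.
\end{proof}

\subsection{Flux loops and the Arf invariant}\label{sec:arf}

Let $C$ have torsion cohomology, and put $C^\dagger=\RHom_R(\overline C,R)$. Then
\begin{equation}\label{eq:orbits}
\B(C)\simeq\bigl(C^\dagger\otimes_\Z^{\mathbb L}C^\dagger\bigr)_{h\Lambda}[1],
\end{equation}
and coarse-graining acts on the right side by the transfer. Suppose that a summand $\Z^k\subset\Lambda$ acts trivially on a complex representing $C^\dagger$. Then $\Psi(C)$ is the tensor product of a complex with torsion homology and the chain complex of the torus $T^k$. Passing to $m\Z^k$ multiplies the component in $H_j(T^k)$ by $m^{k-j}$. Consequently,
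\begin{equation}\label{eq:top}
\text{all components of a quadratic structure die, except possibly the one in }H_k(T^k).
\end{equation}

We apply this to a complex $\G_0$ of abelian groups with finite cohomology, on which $\Lambda$ acts trivially. Then $\G_0^\dagger\simeq\RHom_\Z(\G_0,\Z)[-3]$. Let $\Psi_0$ be the analogue of $\Psi$ over $\Z$, built from integer-valued forms, in which forms on $F^i\times F^{2-i}$ have degree zero and $\tau h=(-1)^{ij}h^t$. Its Poincar\'e objects are the two-dimensional quadratic Poincar\'e complexes over $\Z$. By \eqref{eq:orbits},
\begin{equation}\label{eq:kunneth}
H_0\Psi(\G_0)\cong\bigoplus_{j=0}^3H_{3-j}\Psi_0(\G_0)\otimes H_j(T^3),
\end{equation}
naturally in $\G_0$. The symmetric structure of the torus is the image of $[T^3]$ under the diagonal. So the inclusion $q_0\mapsto q_0\otimes[T^3]$ of the top component is the product in (S3). It is compatible with coarse-graining, and $q_0\otimes[T^3]$ is Poincar\'e if and only if $q_0$ is.

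\begin{prop}\label{prop:arf}
Let $(\G,q)$ be a Poincar\'e complex whose cohomology is finite and lies in degrees $1,2$, and whose class in $L_1(R)$ is zero. After coarse-graining, there is a map $U\to\G$ along which $q$ pulls back to zero, such that $U$ has cohomology only in degree $2$ and $H^2U\to H^2\G$ is bijective.
\end{prop}

\begin{proof}
By the Artin--Rees lemma, $\G$ is quasi-isomorphic to a bounded complex of finite modules. After coarse-graining, $\Lambda$ acts trivially on it. By \eqref{eq:top} we may then assume that $\G=\G_0$ and $q=q_0\otimes[T^3]$. By (S3), $q_0$ has class zero in $L_2(\Z)$. By the naturality of \eqref{eq:kunneth}, it suffices to construct $U$ over $\Z$.

Choose a map $V=\Z^r[-2]\to\G_0$ which is onto on $H^2$. The complex $\Psi_0(V)$ starts in degree $2$, so we may perform surgery on $V$. The result has cohomology only in degree $1$. Being Poincar\'e, it is a lattice $H$ with a unimodular alternating form $\lambda$ and a quadratic refinement $\mu\colon H\to\Z/2$. It has rank $2r$ and Arf invariant zero.

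The complex $\G_0^V$ is represented by a map $\pi\colon H\to\Z^r$, in degrees $1,2$, and $\G_0^V\to\G_0$ is bijective on $H^2$. The sublattice $\ker\pi$ is primitive of rank $r$. By (S1), the restriction of $\lambda$ to it is pulled back from $\G_0$. It therefore factors through the finite group $H^1\G_0$, and is zero.

Choose a symplectic basis $e_1,\dots,e_r,f_1,\dots,f_r$ of $H$ with $e_i\in\ker\pi$. Since $\mu$ is additive on $\ker\pi$, we may assume that $\mu(e_i)=0$ for $i>1$. Whenever $\mu(e_i)=0$, we can arrange $\mu(f_i)=0$ by replacing $f_i$ with $f_i+e_i$ if necessary. If $\mu(e_1)=1$, then $\mu(f_1)$ is the Arf invariant, and is again zero.

Let $H'$ be the span of the $f_i$, and let $U$ be the subcomplex $H'\to\Z^r$ of $\G_0^V$. Since $H'$ is a complement of $\ker\pi$, the complex $U$ has the required cohomology. By (S1), the pullback of $q_0$ to $U$ is pulled back from $(\lambda,\mu)|_{H'}=0$.
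\end{proof}

\subsection{Completeness of the invariant}\label{sec:complete}

\begin{prop}\label{prop:complete}
If two Pauli codes satisfy condition (iv) of Theorem~\ref{thm:A}, then their quadratic defect complexes are isometric after coarse-graining.
\end{prop}

\begin{proof}
Coarse-grain, and identify $(E,\theta)$ with $(E',\theta')$. Consider the Poincar\'e complex $C=(\F\oplus\F',q\oplus-q')$ and the diagonal map $X=E[-1]\to C$. The pullback of the structure to $X$ has spin $\theta-\theta'=0$, by Lemma~\ref{lem:structure}. It dies by Proposition~\ref{prop:detect}. We may therefore perform surgery on $X$. The result $\G=C_X$ has class $[\F]-[\F']=0$ in $L_1(R)$.

We compute cohomology using Lemma~\ref{lem:structure}. The complex $C^X$ has cohomology in degrees $1,2$. The module $H^1C^X$ consists of the pairs $(e,e')$ with $e-e'\in M$. The module $H^2C^X$ projects bijectively to both $H^2\F$ and $H^2\F'$. Thus $H^1\G\cong M$ and $H^2\G=H^2C^X$ are finite.

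Let $U\to\G$ be given by Proposition~\ref{prop:arf}, and let $\Gamma$ be the homotopy fiber product of $C^X$ and $U$ over $\G$. The triangle $X\to\Gamma\to U$ shows that $H^1\Gamma$ is the diagonal copy of $E$, that $H^2\Gamma=H^2C^X$, and that there is no other cohomology. Hence both maps $\Gamma\to\F$ and $\Gamma\to\F'$ are quasi-isomorphisms. By (S1), the pullback of $q\oplus-q'$ to $\Gamma$ is pulled back from $U$, where it vanishes. So $q$ and $q'$ have the same pullback to $\Gamma$.
\end{proof}

\subsection{An anomalous theory of planons}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take the lattice $\Z e\oplus\Z f$ with $\lambda(e,f)=1$ and $\mu(e)=\mu(f)=1$, placed in degree $1$. Since $\mu(2e)=0$, we may perform surgery on $2e$. The result is a Poincar\'e complex $(\G_0,q_0)$ over $\Z$ with Arf invariant one, and $\G_0\simeq\Z/2[-1]\oplus\Z/2[-2]$. By (S3), the class of $q_0\otimes[T^3]$ in $L_1(R)$ is nonzero, and it remains so after any coarse-graining.

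Let $A=\F_2[z^{\pm1}]$, with $x$ and $y$ acting trivially. Evaluation at $z=1$ gives a map $X=A[-2]\to\G_0$ which is onto on $H^2$. The complex $\D X$ is the module $A^\vee$ in degree $0$. By \eqref{eq:orbits}, $\Psi(X)$ is the tensor product of the chains of the horizontal torus $T^2$ with a complex in degrees $\geq-1$. So $H_0\Psi(X)$ has no component in $H_2(T^2)$, and all its classes die by \eqref{eq:top}. After coarse-graining we may perform surgery on $X$.

The result has cohomology only in degree $1$. This module $E$ is an iterated extension of $A^\vee$, $\Z/2$ and a submodule of $A$. It is killed by $8$ and is finitely generated over $S$. After further coarse-graining, $x$ and $y$ act trivially on it. Let $q$ be the Poincar\'e structure on $E[-1]$, and put $\theta=\theta_q$. By Lemma~\ref{lem:plaquette}, the polarization of $\theta$ is an isomorphism $E\to E^\vee$.

Suppose that a Pauli code had this module and this spin. By Lemma~\ref{lem:structure}, its defect complex would be $E[-1]$, with a structure of spin $\theta$. By Proposition~\ref{prop:detect}, that structure would agree with $q$ after coarse-graining. But the class of a defect complex is zero, and that of $q$ is not.
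\end{proof}

\section{Invariance under almost local isomorphisms}\label{sec:invariance}

In this section $\rho$ and $\rho'$ are the states of two Pauli codes, with ancillas included, and $\alpha\colon\A'\to\A$ is an almost local isomorphism with $\rho\circ\alpha=\rho'$. After regrouping sites, both codes are invariant under $\Lambda$. A \emph{box} is a product of three finite intervals.

\subsection{Local indistinguishability}

\begin{lem}\label{lem:box}
Let $G$ be a finite abelian group and $V\subset G[\Lambda]$ a submodule. Then $V$ has a finite set of generators such that every element of $V$ supported in a box is an integer combination of translates of generators supported in that box.
\end{lem}

\begin{proof}
For $\mu\in\mathbb N^3$, let $V_\mu$ consist of the elements of $V$ supported in $\prod_i[0,\mu_i]$. Write $x^\lambda$ in degree $\mu$ as $u^\lambda w^{\mu-\lambda}$. Then $\bigoplus_\mu V_\mu$ is a graded submodule of the Noetherian module $G[u_1,u_2,u_3,w_1,w_2,w_3]$. Take homogeneous generators.
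\end{proof}

Fix such generators of $L$. The \emph{support} of a character $s$ of $L$ is the set of $\lambda$ such that $s$ is nonzero on the $\lambda$-translate of some generator. Let $\Pi_{s,Y}$ be the projector onto the subspace where the generators located in $Y$ take the values prescribed by $s$, and put $h_\lambda=1-\Pi_{0,\{\lambda\}}$. There is a constant $r_0$ such that, for every box $Y$:
\begin{enumerate}[(B1)]
\item If $O\in\A_Y$ and $\Pi=\Pi_{s,Y^{+r_0}}$, then $\Pi O\Pi=\rho_s(O)\Pi$. In particular, $\rho_s(O)$ depends only on the restriction of $s$ to $Y^{+r_0}$.
\item Every element of $\partial P$ supported in $Y$ is the syndrome of a Pauli operator supported in $Y^{+r_0}$.
\end{enumerate}
For (B1), note that a Pauli operator supported in $Y$ either fails to commute with a nearby generator, or lies in $L$ and is a product of nearby generators. For (B2), apply Lemma~\ref{lem:box} to $\partial P$. The same notation, with primes, is used for the second code.

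The algebra $\A$ acts on a Hilbert space with orthonormal basis $|s\rangle$, $s\in L^*$, where $|s\rangle$ represents $\rho_s$ and $W(a)|s\rangle$ is proportional to $|s+\partial a\rangle$. This space is the direct sum of irreducible subspaces $\mathscr H_e$, $e\in E$. They are pairwise inequivalent, since the stabilizers have different joint eigenvalues on them.

\subsection{Superselection sectors}

Call a map $\phi$ between modules \emph{bounded} if, for each $e$, the set $\{x^{-\lambda}\phi(x^\lambda e)\mid\lambda\in\Lambda\}$ is finite.

\begin{prop}\label{prop:sectors}
There is a bijection $\phi\colon E\to E'$ such that $\mathscr H_e$, regarded as a representation of $\A'$ through $\alpha$, is equivalent to $\mathscr H'_{\phi(e)}$. Both $\phi$ and $\phi^{-1}$ are bounded.
\end{prop}

\begin{proof}
Let $s\in L^*$ be supported in a finite set $Y$, and let $\lambda$ be far from $Y$. The operator $\alpha(h'_\lambda)$ is close to one supported in a box around $\lambda$ on which $\rho_s$ agrees with $\rho$, by (B1). Also $\rho(\alpha(h_\lambda'))=0$. Summing over $\lambda$ gives
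\begin{equation}\label{eq:tail}
\sum_{\lambda\notin Y^{+r}}\rho_s(\alpha(h'_\lambda))\leq|Y|\,\epsilon(r),
\end{equation}
where $\epsilon$ decays faster than every power and does not depend on $s$ or $Y$.

By the Borel--Cantelli lemma, the joint spectral measure of the stabilizers of $L'$ in the state $\rho_s\circ\alpha$ is concentrated on the countable set $L'^*$. It therefore has an atom $s'$. The irreducible representation $\mathscr H_{[s]}$ of $\A'$ then contains a vector representing $\rho'_{s'}$, so it is equivalent to $\mathscr H'_{[s']}$. This defines $\phi$, and the same argument for $\alpha^{-1}$ defines its inverse.

Choose $r$ with $|Y|\epsilon(r)<1$. By \eqref{eq:tail}, $\phi(x^\lambda[s])$ has a representative supported in $\lambda+Y^{+r}$, for every $\lambda$. So $\phi$ is bounded, and likewise $\phi^{-1}$.
\end{proof}

We identify the two Hilbert spaces by these equivalences. Let $\xi_s\in\mathscr H'_{\phi[s]}$ be the vector corresponding to $|s\rangle$. It represents $\rho_s\circ\alpha$.

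\subsection{Fusion and spin}

We work at a large scale $r$, and $\approx$ means that the difference tends to zero as $r\to\infty$. All boxes have sides $O(r)$. Their volumes are polynomial in $r$, so the tails of $\alpha$ at distances proportional to $r$ are negligible. Together with (B1), this gives the following. If $O\in\A_Y$ and $O'\in\A'_Y$ have norm at most one, and $s_1-s_2$ is supported at distance at least $r/10$ from the box $Y$, then
\begin{equation}\label{eq:far}
\rho_{s_1}(O\,\alpha(O'))\approx\rho_{s_2}(O\,\alpha(O')).
\end{equation}

\begin{lem}\label{lem:dress}
Let $Y_0,\dots,Y_k$ be boxes at mutual distances at least $r/2$, with $k$ fixed. Let $s_j\in L^*$ and $s_j'\in L'^*$ be supported in $Y_j$, with $[s_j']=\phi[s_j]$. There are unitaries $w_j\in\A'$, supported in $Y_j^{+r/20}$, such that for all $i\neq j$, up to a phase,
\begin{equation}\label{eq:dress}
w_iw_j|s_i'+s_j'\rangle\approx\xi_{s_i+s_j}.
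\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:tail}, $\xi_{s_j}$ is close to a unit vector in the span of the $|s'\rangle$ with $[s']=[s_j']$ and with $s'$ supported in $Y_j^{+r/40}$. By (B2), this vector is $O|s_j'\rangle$ for an operator $O$ supported in the box $Y=Y_j^{+r/30}$. Let $\Pi=\Pi'_{s_j',Y^{+r_0}}$. By (B1), $\Pi O^*O\Pi=\Pi$. Thus $O\Pi$ is a partial isometry in the matrix algebra of $Y_j^{+r/20}$, and it extends to a unitary $w_j$ there. We have $w_j|s_j'\rangle\approx\xi_{s_j}$.

Let $\zeta=w_i^*w_j^*\xi_{s_i+s_j}$, and let $\Pi_j$ prescribe the values $s_j'$ on $Y_j^{+r/10}$. By \eqref{eq:far},
\[
\langle\zeta,\Pi_j\zeta\rangle=\rho_{s_i+s_j}\bigl(\alpha(w_j\Pi_jw_j^*)\bigr)\approx\rho_{s_j}\bigl(\alpha(w_j\Pi_jw_j^*)\bigr)\approx1,
\]
and similarly for $i$. The projectors $h'_\lambda$ located outside these two boxes commute with $w_i$ and $w_j$. By \eqref{eq:tail}, their total expectation in $\zeta$ tends to zero. So $\zeta$ has syndrome $s_i'+s_j'$ with probability tending to one.
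\end{proof}

\begin{prop}\label{prop:isometry}
The bijection $\phi$ is additive, and $\theta'\circ\phi=\theta$.
\end{prop}

\begin{proof}
Let $s_0$ represent $e\in E$. In \eqref{eq:spin} we may take $t_i=f^{-1}a$, where $f$ is $f_x$ or $f_y$ and $\partial a=fs_0$. The part of $t_i$ at horizontal distance $n$ from the origin has vertical extent $O(n)$. Cut $t_i$ off at distance $r$, obtaining $t_i^r\in P$, and put $s_i=s_0-\partial t_i^r$. For a suitable constant $c$, the syndromes $s_0,\dots,s_3$ all represent $e$ and are supported in the boxes
\[
Y_0=[-c,c]^2\times[-cr,cr],\qquad Y_i=rv_i+Y_0 .
\]
The operator $T_i=W(-t_i^r)$ is supported in the smallest box $Z_i$ containing $Y_0$ and $Y_i$. The same construction for a representative $s_0'$ of $\phi(e)$ gives $s_i'$ and $T_i'$, in the same boxes.

For additivity, represent one charge $e_0$ and its image in $Y_0$, and another charge $e_1$ and its image in $Y_1$. The two sides of \eqref{eq:dress} lie in $\mathscr H'_{\phi(e_0)+\phi(e_1)}$ and $\mathscr H'_{\phi(e_0+e_1)}$. For large $r$ they are not orthogonal, so these sectors coincide.

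For the spin, consider the word
\[
\mathcal W(T)=T_3^{-1}T_1T_2^{-1}T_3T_1^{-1}T_2 .
\]
For large $r$, the commutation relations give $\mathcal W(T)=\ee(-\theta(e))$ and $\mathcal W(T')=\ee(-\theta'(\phi(e)))$. Applied from the right to a pair of charges at the positions $\{0,1\}$, the word passes through
\[
\{0,1\},\ \{2,1\},\ \{2,0\},\ \{2,3\},\ \{0,3\},\ \{1,3\},\ \{1,0\}.
\]
Take $w_0,\dots,w_3$ from Lemma~\ref{lem:dress}, and write
\[
\eta_{ij}=w_iw_j|s_i'+s_j'\rangle,\qquad \xi_{ij}=\xi_{s_i+s_j},\qquad V_i=w_iT_i'w_0^{-1},\qquad\widetilde T_i=\alpha^{-1}(T_i).
\]
Let $j\notin\{0,i\}$. Since $w_j$ commutes with $T_i'$, we have $V_i\eta_{0j}=w_iw_jT_i'|s_0'+s_j'\rangle$, which is proportional to $\eta_{ij}$. Following the six steps, we obtain
\begin{equation}\label{eq:word}
\mathcal W(V)\eta_{01}=\ee(-\theta'(\phi(e)))\,\eta_{01}.
\end{equation}

On the other hand, $\widetilde T_i\xi_{0j}$ is proportional to $\xi_{ij}$. By \eqref{eq:dress}, $\xi_{0j}$ is an approximate eigenvector of $\widetilde T_i^{-1}V_i$. The box $Y_j$ is at distance $r-2c$ from $Z_i$, so \eqref{eq:far} shows that the eigenvalue is
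\[
\rho_{s_0+s_j}\bigl(T_i^{-1}\alpha(V_i)\bigr)\approx\rho_{s_0}\bigl(T_i^{-1}\alpha(V_i)\bigr)=:c_i .
\]
This number does not depend on $j$, and $|c_i|\approx1$. Hence $V_i\xi_{0j}\approx c_i\widetilde T_i\xi_{0j}$ and $V_i^{-1}\xi_{ij}\approx c_i^{-1}\widetilde T_i^{-1}\xi_{ij}$. Each letter occurs in $\mathcal W$ once with each sign, so the factors $c_i$ cancel:
\[
\mathcal W(V)\xi_{01}\approx\mathcal W(\widetilde T)\xi_{01}=\ee(-\theta(e))\,\xi_{01}.
\]
Comparing with \eqref{eq:word} and letting $r\to\infty$ gives $\theta'(\phi(e))=\theta(e)$.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Assume (i). Propositions~\ref{prop:sectors} and~\ref{prop:isometry} give a bounded isomorphism $E\to E'$, with bounded inverse, which preserves the spin. Proposition~\ref{prop:periodic} in the appendix then gives (iv). Condition (iv) implies (ii), by Proposition~\ref{prop:complete} and Theorem~\ref{thm:B}. Clearly (ii) implies (i), and (iii) implies (ii).

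Finally, assume (ii) and include the ancillas in $\rho$ and $\rho'$. We use the swap construction of \cite{ANW}. In $\A\otimes\A'$, the unitaries which exchange $\alpha(\A'_{\{\lambda\}})\otimes1$ with $1\otimes\A'_{\{\lambda\}}$ are local and commute with each other. Their product is a finite-depth circuit. For any product state $\pi$ on $\A'$, it carries $\rho\otimes\pi$ to $(\pi\circ\alpha^{-1})\otimes\rho'$. This gives (iii).
\end{proof}

\appendix

\section{Bounded and periodic isomorphisms}\label{app}

An aperiodic circuit can permute layers of planons in an aperiodic way, so the map $\phi$ of Section~\ref{sec:invariance} need not be periodic. We show that it is periodic on the charges which have nothing to do with planons, and we repair it on the others. The first step is a linear relative of the isomorphism rigidity of algebraic $\Z^d$-actions \cite{KS}.

Write $\phi^\lambda=x^{-\lambda}\phi x^\lambda$. Call a one-dimensional prime $\mathfrak p\subset R$ of characteristic $p>0$ \emph{flat} if it contains $x^\gamma-1$ for all $\gamma$ in a subgroup of rank two. Every point of the torus over $\overline\F_p$ has finite order. So $\mathfrak p$ is flat if and only if the geometric components of its curve are cosets of subtori.

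\begin{lem}\label{lem:rigid}
Let $A$ and $B$ be torsion modules of dimension at most one. Suppose that the support of $A$ contains no flat prime, and that $B$ has no nonzero finite submodule. Then every bounded additive map $\phi\colon A\to B$ is periodic.
\end{lem}

\begin{proof}
Let $\mathcal G(B)$ be the group of functions $\Lambda\to B$ with finite range, modulo the periodic ones, with the action $(x^\mu f)(\lambda)=x^\mu f(\lambda+\mu)$. The map $a\mapsto(\lambda\mapsto\phi^\lambda(a))$ is an $R$-linear map $A\to\mathcal G(B)$. If it vanishes, then $\lambda\mapsto\phi^\lambda(a)$ is periodic for each of finitely many generators $a$, and so $\phi$ is periodic. We show that $\Hom_R(A,\mathcal G(B))=0$.

The functor $\mathcal G$ is exact. Using the sequences $0\to B[p]\to B\to pB\to0$, we may assume that $pB=0$ for a prime $p$. Then $\mathcal G(B)=B\otimes_{\F_p}\mathcal G(\F_p)$, and any map from $A$ lands in $B\otimes W$ for a finitely generated submodule $W\subset\mathcal G(\F_p)$. A function with finite orbit modulo periodic functions generates a finite module, and so is periodic. Hence $W$ has no nonzero finite submodule.

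Extend scalars to $\overline\F_p$. The associated varieties $C$ of $B$ are curves, and the associated varieties $V$ of $W$ have positive dimension. Over the product of two tori, the associated varieties of $B\otimes W$ are the products $C\times V$. For the diagonal action they are the closures of the images $C\cdot V$ under multiplication.

If the map from $A$ is nonzero, one of these closures lies in the support of $A$, and is a curve. It then equals $Cv$ for every $v\in V$. So the stabilizer of $C$ is infinite, and contains a one-dimensional subtorus. Therefore $Cv$ is a coset of a subtorus, contrary to the hypothesis on $A$.
\end{proof}

\begin{prop}\label{prop:periodic}
Let $(E,\theta)$ and $(E',\theta')$ come from Pauli codes. Suppose that there is a bounded isomorphism $\phi\colon E\to E'$, with bounded inverse, which preserves the spin. Then there is a periodic isomorphism which preserves the spin.
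\end{prop}

\begin{proof}
If $a$ is fixed by a subgroup $\Gamma\subset\Lambda$, then $x^{-\gamma}\phi(a)=\phi^\gamma(a)$ for $\gamma\in\Gamma$. So $\phi(a)$ has finite $\Gamma$-orbit. In particular, $\phi(M)=M'$.

Let $E_0\subset E$ be the largest submodule with no flat prime in its support. Let $\mathfrak p_1,\dots,\mathfrak p_k$ be the flat primes in the support of $E$, and let $E_j$ consist of the elements killed by a power of $\mathfrak p_j$. Then $E/\sum_{j\geq0}E_j$ is finite.

For $j\geq1$, the module $E_j$ is fixed pointwise by a subgroup $\Gamma_j$ of rank two. This subgroup meets the $z$-axis trivially, because $E$ is finitely generated over $S$. The map $\phi$ sends $E_j$ into the submodule $E_j'$ of elements with finite $\Gamma_j$-orbit. After shrinking $\Gamma_j$, we may assume that it fixes $E_j'$. By Lemma~\ref{lem:rigid}, we may coarse-grain so that $\phi\colon E_0\to E'/M'$ is $R$-linear.

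We first make $\phi$ periodic along the $z$-axis. Choose generators $e_a$ of $E$ and $e'_a$ of $E'$ over $S$. Let $\widetilde E\to E$ be the corresponding free cover over $S$, and let $V_w\subset\widetilde E$ be the $\Z$-span of the $z^le_a$ with $|l|\leq w$. Put $\phi_i=z^{-i}\phi z^i$. The elements $\phi_i(e_a)$ and $\phi_i^{-1}(e'_a)$ range over finite sets. So we can choose $w$ with the following properties:
\begin{itemize}
\item $V_w$ contains $S$-generators of the kernel of $\widetilde E\to E$, and of the preimage of each $E_j$;
\item $V_w$ contains lifts of all elements of $M$, and of all the elements $\phi_i^{-1}(e_a')$;
\item for $|l|>w$, we have $b(e_a,z^le_{a'})=0$ and $b'(\phi_i(e_a),z^l\phi_{i'}(e_{a'}))=0$ for all $a,a',i,i'$.
\end{itemize}
By the pigeonhole principle, there are $i_0$ and $n\geq1$ such that $\phi_{i_0}$ and $\phi_{i_0+n}$ agree on $V_w$. Define $\psi\colon\widetilde E\to E'$ by
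\[
\psi(z^ie_a)=z^i\phi_{[i]}(e_a),
\]
where $[i]$ is the representative of $i \bmod n$ in $[i_0,i_0+n)$. This map commutes with $z^n$, and for every $i$,
\begin{equation}\label{eq:window}
z^{-i}\psi z^i=\phi_{[i]}\quad\text{on }V_w .
\end{equation}

By \eqref{eq:window} and the first property, $\psi$ descends to $E$, maps $E_j$ into $E_j'$ for $j\geq1$, and agrees with $\phi$ on $E_0$ modulo $M'$. By the second property, it is surjective, and it is injective on $M$. It preserves $\theta$ on the elements $z^ie_a$. By \eqref{eq:window} and the third property, it preserves $b$ on all pairs of them. So $\psi$ preserves $\theta$. Its kernel lies in the radical of $b$, which is $M$ by Lemma~\ref{lem:structure}. Hence $\psi$ is an isomorphism.

It remains to see that $\psi$ is periodic in all directions. Choose $m$ such that $m\Lambda\subset\Gamma_j+\Z(0,0,n)$ for all $j\geq1$, and let $\lambda\in m\Lambda$. On $E_j$ and $E'_j$, the translation $x^\lambda$ acts as the same power of $z^n$. So $\psi^\lambda=\psi$ on $E_j$ for $j\geq1$. On $E_0$ we have $\psi^\lambda\equiv\psi$ modulo $M'$. Thus $\psi^\lambda-\psi$ induces a map from the finite module $E/\sum_jE_j$ to $E'/M'$ which commutes with $z^n$. This map is zero, since $E'/M'$ has no nonzero element with finite $z$-orbit.

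Therefore $\psi^\lambda-\psi$ belongs to the finite group of maps $E\to M'$ which commute with $z^n$. The orbit of $\psi$ under $m\Lambda$ is finite, and $\psi$ is periodic.
\end{proof}

\end{document}
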